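\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\RN}{\mathbb{R}^N}
\newcommand{\IG}{\mathcal{G}}
\newcommand{\IM}{\mathcal{M}}
\newcommand{\IN}{\mathcal{N}}
\newcommand{\IS}{\mathcal{S}}
\newcommand{\IZ}{\mathcal{Z}}
\newcommand{\IP}{\mathcal{P}}
\newcommand{\La}{\mathcal{L}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\var}{\varepsilon}
\newcommand{\sg}{\mathsf{g}}
\newcommand{\su}{\mathsf{u}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\nest}{\triangleright}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\begin{document}

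\title[Optimal anisotropic regularity for Lagrangian flows]
{Optimal anisotropic regularity\\ for Lagrangian flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which entries of the gradient of a vector field may be singular integrals of measures, the others being singular integrals of integrable functions, without loss of uniqueness and stability for regular Lagrangian flows. Up to a permutation of the coordinates, one may take all the entries below the diagonal and one diagonal entry. If the divergence is locally integrable, one may take the whole diagonal. For every pattern not contained in one of these we construct a H\"older continuous field with two flows. The singular integrals act in all the variables, and the triangular structure may depend measurably on the point. The stability estimate contains those of Bohun, Bouchut and Crippa and of Nguyen, and removes from the latter the assumption on the divergence.
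\end{abstract}

\maketitle

\section{Introduction}

\subsection{Flows of non smooth vector fields}

A regular Lagrangian flow of $b:[0,T]\times\RN\to\RN$ selects, for almost every $x$, a solution of
$$
\partial_tX(t,x)=b(t,X(t,x)),\qquad X(0,x)=x,
$$
in such a way that the Lebesgue measure is compressed at most by a bounded factor. Under bounds on the divergence, such a flow exists and is unique for Sobolev fields (DiPerna and Lions \cite{DL}) and for $BV$ fields (Ambrosio \cite{Am}). Bianchini and Bonicatto \cite{BB} treated nearly incompressible $BV$ fields, whose divergence may be singular. Their construction has recently been revisited under a one-sided compression bound in \cite{ABRV}.

\subsection{Quantitative estimates and singular integrals}

The method of Crippa and De Lellis \cite{CDL} compares the flows $X$, $\bar X$ of two fields $b$, $\bar b$ directly. It leads to the \emph{fundamental estimate}: for all $\gamma,r,\eta>0$ there are $\lambda$ and $C$ with
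\begin{equation}\label{e:fund}
\La^N\big(B_r\cap\{|X(t,\cdot)-\bar X(t,\cdot)|>\gamma\}\big)\le C\|b-\bar b\|_{L^1((0,T)\times B_\lambda)}+\eta ,
\end{equation}
where no regularity of $\bar b$ is involved. Jabin \cite{Ja} extended the method to $W^{1,1}$ and to $SBV$ fields. Bouchut and Crippa \cite{BC} proved \eqref{e:fund} when $Db$ is a singular integral of an $L^1$ function.

If $Db$ is a singular integral of a measure, uniqueness can fail \cite[Proposition 1]{Ng}, so some structure is needed. Bohun, Bouchut and Crippa \cite{BBC} split $\RN=\R^{n_1}\times\R^{n_2}$ and proved \eqref{e:fund} when measures occur only in the block $D_1b_2$. Their singular integrals act in $x_1$ only, each entry of $Db$ must be a finite sum of products $\gamma(t,x_2)\,Sg(t,x_1)$, and $b\in L^p_\loc$ for some $p>1$. They point out that their proof does not cover singular integrals in $\RN$. See \cite{ACF,CL} for variants. In another direction, Nguyen \cite{Ng} proved \eqref{e:fund} for singular integrals of $BV$ functions with integrable divergence.

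\subsection{The results of this paper}

Given $P\subset\{1,\dots,N\}^2$, let $\mathcal V(P)$ be the class of fields with the growth {\bf (R1)} of Section~\ref{s:rlf} such that each $\partial_jb_i$ is a finite sum of singular integrals in $\RN$ of elements of
$$
L^1((0,T);\IM(\RN))\quad\text{if }(i,j)\in P,\qquad L^1((0,T)\times\RN)\quad\text{if }(i,j)\notin P.
$$
Here $\IM$ denotes the finite measures.

\begin{theorem}\label{t:class}
For $N\ge2$ the following are equivalent.
\begin{itemize}
\item[(i)] The fundamental estimate holds for every $b\in\mathcal V(P)$.
\item[(ii)] Every $b\in\mathcal V(P)$ has at most one regular Lagrangian flow.
\item[(iii)] After a permutation of the coordinates, $P\subset\{(i,j):j<i\}\cup\{(h,h)\}$ for some $h$.
\end{itemize}
If {\rm(i)} and {\rm(ii)} are restricted to fields with $\dive b\in L^1_\loc([0,T]\times\RN)$, the equivalence holds with $P\subset\{(i,j):j\le i\}$ in {\rm(iii)}.
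\end{theorem}

For instance, in $\R^3$ the structure
$$
Db=\begin{pmatrix}
S*L^1&S*L^1&S*L^1\\
S*\IM&S*\IM&S*L^1\\
S*\IM&S*\IM&S*L^1
\end{pmatrix}
$$
gives uniqueness, and it ceases to do so if any further $L^1$ is replaced by $\IM$.

The positive part follows from Theorem~\ref{t:fund}, in which the coordinates that make $Db$ triangular may vary from point to point. That theorem contains the main theorem of \cite{BBC}, without the $L^p$ assumption. It also covers singular integrals of $BV$ functions with arbitrary divergence. For $BV$ fields themselves, this gives another route to the uniqueness of the flow known from \cite{BB,ABRV}.

As in \cite{Bo,Am,BBC}, the entries below the diagonal are handled by measuring different coordinates at very different scales. We never dilate the kernels: all increments are estimated by one isotropic maximal function, and the large constants fall only on the more regular entries. No choice of scales makes a diagonal entry small. To allow $\partial_hb_h$ we monitor one more quantity, the \emph{mass} in a box lying between the two particles in the direction $e_h$. In one dimension this mass is conserved. The estimate of its flux is akin to the cylinders of approximate flow of \cite{BB}. Nearly empty boxes, for which the mass gives no information, are dealt with by a covering lemma.

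The counterexamples use nested moving cubes, in the tradition of \cite{Ai,De,Ku}. Their basic element is a travelling wave which deforms each particle by a fixed matrix for a short time, and whose gradient is, up to a small error, a singular integral of small norm of a probability measure. Nesting such waves amplifies perturbations that are small in $W^{1,1}$, until distinct particles collide.

\section{Background material}

We write $|E|=\La^N(E)$ and $\phi_r=r^{-N}\phi(\cdot/r)$. A \emph{box} is a product of bounded open intervals, and $M$ is the Hardy--Littlewood maximal operator.

\subsection{Singular integrals}

\begin{defin}
For $K\in\mathcal S'(\RN)$ which is a function away from the origin, set
$$
\|K\|_{(p)}=\|u\mapsto K*u\|_{L^p\to L^p}+\sup_{R>0}R^{N(1-1/p)}\|K\|_{L^p(\{|x|>R\})}.
$$
We call $K$ a \emph{singular kernel} if $\|K\|_{(p)}<\infty$ for all $p>1$ close enough to $1$.
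\end{defin}

By Calder\'on--Zygmund theory \cite{St}, this includes the Dirac mass and the kernels \emph{of fundamental type} used in \cite{BC,BBC}. These are $C^1$ off the origin, satisfy $|K|+|x||\nabla K|\le C|x|^{-N}$, and have bounded integrals over annuli centred at $0$. It also includes the kernels $\Omega(x/|x|)|x|^{-N}$ with $\Omega\in L^q(\mathbb S^{N-1})$ of mean zero, $q>1$ \cite{CZ}, hence those of \cite{Ng}. Since $\|\hat K\|_\infty\le\|K\|_{(p)}$, convolution with a finite measure or with another singular kernel is defined by multiplying Fourier transforms.

\begin{lemma}\label{l:alg}
$\|K_1*K_2\|_{(p)}\le C\|K_1\|_{(p)}\|K_2\|_{(p)}$.
\end{lemma}

\begin{proof}
Take $\chi\in C^\infty_c(B_{1/2})$ equal to $1$ on $B_{1/4}$, and put $K_i'=\chi(\cdot/R)K_i$, $K_i''=K_i-K_i'$. On $\{|x|>R\}$ we have $K_1*K_2=K_2*K_1''+K_1'*K_2''$. Now $\|K_i''\|_p\le CR^{-N(1-1/p)}\|K_i\|_{(p)}$, and the operator norm of $K_1'$ is at most $\|\hat\chi\|_1$ times that of $K_1$.
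\end{proof}

\subsection{The truncated grand maximal function}

We use a truncated version of the grand maximal function of \cite{FS}. For a scalar or matrix valued distribution $f$, let
$$
\IG_\delta f(x)=\sup\big\{|\phi_r*f(x)|:\ \delta\le r\le1,\ \phi\in C^\infty_c(B_1),\ [\phi]_{C^{1/2}}\le1\big\}.
$$
For time dependent $f$ this is taken in $x$, and it is set equal to $0$ for $t\notin(0,T)$.

\begin{defin}
We call $f$ \emph{critical} if, for every $\lambda>0$,
\begin{equation}\label{e:crit}
\frac1{|\log\delta|}\int_0^T\!\!\int_{B_\lambda}\IG_\delta f\,dx\,dt
\end{equation}
is bounded for $0<\delta<1/2$, and \emph{subcritical} if in addition it tends to $0$ with $\delta$. For $U\subset\R\times B_\lambda$ we set $[f]_U=\limsup_{\delta\to0}|\log\delta|^{-1}\int_U\IG_\delta f$.
\end{defin}

\begin{lemma}\label{l:si}
Let $K$ be a singular kernel and $\mu\in L^1((0,T);\IM(\RN))$. Then $K*\mu$ is critical, with \eqref{e:crit} at most $C_{p,\lambda}\|K\|_{(p)}\|\mu\|$, and
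\begin{equation}\label{e:si}
[K*\mu]_U\le C_p\|K\|_{(p)}\,|\mu^s|(\overline U),
\end{equation}
where $\mu^s$ is the singular part of $\mu$ as a measure on $\R^{1+N}$. For $g\in L^1((0,T)\times\RN)$ the distribution $K*g$ is subcritical, uniformly on equi-integrable families.
\end{lemma}

\begin{proof}
Let $\|K\|_{(p)}=1$, so that $\int_{R<|y|<2R}|K|\le C$ for all $R$. Fix $\chi\in C_c^\infty(B_1)$ equal to $1$ near $0$. For $|x|\le2r$ write $\phi_r(x-y)=\phi_r(x)\chi(y/r)+\psi(y)$. The first term contributes at most $Cr^{-N}\|\hat K\|_\infty\|\hat\chi\|_1$ to $\phi_r*K(x)$. The function $\psi$ is smooth, supported in $B_{3r}$, and $|\psi(y)|\le Cr^{-N}(|y|/r)^{1/2}$. Since $\psi(0)=0$, the Fourier transform of $\psi\chi(\cdot/s)$ tends to $0$ in $L^1$ as $s\to0$, so $\langle K,\psi\rangle=\int K\psi$. Hence $|\phi_r*K(x)|\le Cr^{-N}$.

If instead $|x|>2r$ and $R<|x|<2R$, then $|\phi_r*K(x)|\le CM(K1_{\{|y|>R/2\}})(x)$. The $L^p$ bound for $M$ now gives
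$$
\int_{B_{2\delta}}\IG_\delta K\le C,\qquad \int_{R<|x|<2R}\IG_\delta K\le C\quad\text{for all }R>0.
$$
Thus the integral of $\IG_\delta K$ over any ball of radius $\lambda$ is at most $C|\log\delta|+C_\lambda$, and it is bounded independently of $\delta$ once a fixed neighbourhood of $0$ is removed. As $\IG_\delta(K*\mu_t)\le(\IG_\delta K)*|\mu_t|$, we get criticality, and \eqref{e:si} with $|\mu|$ in place of $|\mu^s|$.

Finally, write $g=g_1+g_2$ with $g_1$ small in $L^1$ and $g_2\in L^1\cap L^2$. This can be done uniformly on an equi-integrable family. Since $\IG_\delta(K*g_2)\le CM(K*g_2)\in L^2$, the last claim follows, and with it \eqref{e:si}.
\end{proof}

\subsection{Boxes of low density}

The next lemma is a form of the Solyanik estimate for the strong maximal function, due to Hagelstein and Parissis \cite{HP}. What matters is that the shape of the boxes plays no role.

\begin{lemma}\label{l:sol}
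Let $0\le\rho\le1$ and let $E\subset\RN$ be a countable union of boxes $B$ with $\fint_B\rho\le\theta$. Then $\int_E\rho\le2N\theta^{1/N}|E|$.
\end{lemma}

\begin{proof}
We may assume the union finite. For $N=1$, pass to a subcover with overlap at most $2$. For $N>1$ write each box as $I\times B'$. Let $E_1$ be the union of those segments $I\times\{x'\}$, $x'\in B'$, on which the mean of $\rho$ is at most $\theta^{1/N}$. The case $N=1$ gives $\int_{E_1}\rho\le2\theta^{1/N}|E|$. By Chebyshev's inequality, $1_{E\setminus E_1}$ has mean at most $\theta^{(N-1)/N}$ on every slice $\{x_1\}\times B'$, $x_1\in I$. Induction on the slices gives $|E\setminus E_1|\le2(N-1)\theta^{1/N}|E|$.
\end{proof}

\section{Regular Lagrangian flows}\label{s:rlf}

We use the standard growth condition
\begin{itemize}
\item[{\bf(R1)}] $b/(1+|x|)=\tilde b_1+\tilde b_2$ with $\tilde b_1\in L^1((0,T);L^1(\RN))$ and $\tilde b_2\in L^1((0,T);L^\infty(\RN))$.
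\end{itemize}

\begin{defin}
A measurable map $X:[0,T]\times\RN\to\RN$ is a \emph{regular Lagrangian flow} of $b$, with compressibility constant $L$, if $X(\cdot,x)$ is an absolutely continuous integral curve of $b$ starting at $x$ for a.e.\ $x$, and $X(t,\cdot)_\#\La^N\le L\La^N$ for every $t$.
\end{defin}

Under {\bf(R1)} this is equivalent to the renormalized formulation of \cite{BC,BBC}: renormalizing with $\log(1+|z|^2)$ shows that almost every trajectory is bounded, and truncated coordinate functions then give the equation. Other initial times are obtained by translation. Along almost every trajectory,
$$
\log(1+|X(t,x)|)\le\log(1+|x|)+\int_0^T|\tilde b_1(s,X(s,x))|\,ds+\|\tilde b_2\|_{L^1L^\infty}.
$$
Therefore
\begin{equation}\label{e:super}
\big|\{x\in B_r:\ \sup_t|X(t,x)|\ge\lambda\}\big|\to0\quad\text{as }\lambda\to\infty,
\end{equation}
at a rate depending only on $r$, $L$ and the norms in {\bf(R1)}.

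\section{Regularity assumptions}

A \emph{frame} is a system of orthonormal coordinates together with an index $h$. The entry $(i,j)$ of a matrix is \emph{constrained} if $j\ge i$ and $(i,j)\ne(h,h)$. We denote by $\Pi$ the projection onto the constrained entries. Our convention is $(Db)_{ij}=\partial_jb_i$.

\begin{itemize}
\item[{\bf(R2)}] $b\in L^1_\loc([0,T]\times\RN)$ and $Db$ is critical. Moreover, for all $\lambda,\omega>0$ there are finitely many open sets $U_a\subset\R\times B_{\lambda+1}$, covering $[0,T]\times\overline B_\lambda$ with overlap at most $2^{N+1}$, and frames with projections $\Pi_a$, such that
$$
\sum_a[\Pi_aDb]_{U_a}\le\omega .
$$
\end{itemize}
The simplest case is that of a \emph{fixed frame}: $Db$ is critical and $\Pi Db$ is subcritical. The fields considered below are assumed to be in $L^1_\loc([0,T]\times\RN)$.

\subsection{The split case}\label{ss:split}

In \cite{BBC} the entries of $Db$ are sums of terms $f=\gamma(t,x_2)(K*g)(t,x_1)$, where $K$ is of fundamental type in $\R^{n_1}$ and $\gamma\in L^\infty((0,T);L^q(\R^{n_2}))$, $q>1$. The datum $g$ is a measure in the block $D_1b_2$, and an integrable function elsewhere. If $\phi$ is an admissible test function for $\IG_\delta$ in $\RN$, then $\phi(\cdot,y_2)$ is admissible in $\R^{n_1}$. Hence
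$$
\IG_\delta f(t,x)\le C\,M\gamma(t,x_2)\,\IG_\delta(K*g)(t,x_1).
$$
By Lemma~\ref{l:si} in $\R^{n_1}$, {\bf(R2)} holds with a fixed frame. The bound and the rate in \eqref{e:crit} depend only on the norms of the kernels, of $\gamma$ and of the measures, and on the equi-integrability of the other data.

\subsection{Measurably triangular structure}

Suppose that
\begin{equation}\label{e:rep}
Db=\sum_{l=1}^mK_l*\mu_l ,
\end{equation}
with scalar singular kernels $K_l$ and matrix valued $\mu_l\in L^1((0,T);\IM(\RN))$. Put $\sigma=\sum_l|\mu_l^s|$ and $\mu_l^s=A_l\sigma$.

\begin{propos}\label{p:tri}
Condition {\bf(R2)} holds in each of the following cases.
\begin{itemize}
\item[(a)] For $\sigma$-a.e.\ $(t,x)$ there is a frame in which $\Pi A_l(t,x)=0$ for all $l$.
\item[(b)] For $\sigma$-a.e.\ $(t,x)$ there is a frame in which all the $A_l(t,x)$ are lower triangular, and $\dive b\in L^1_\loc([0,T]\times\RN)$.
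\end{itemize}
\end{propos}

\begin{proof}
Criticality follows from Lemma~\ref{l:si}. The tuple $A=(A_l)_l$ takes values in the closed set $\mathcal T$ of tuples with the stated property. Approximate $A$ in $L^1(\sigma)$ by a uniformly continuous $\tilde A$. Cover $[0,T]\times\overline B_\lambda$ by open cubes $U_a$ of side $3s/2$ with centres $c_a\in s\mathbb Z^{1+N}$. Let $A^a$ be a point of $\mathcal T$ nearest to $\tilde A(c_a)$, and use on $U_a$ a frame given by $A^a$. Since $|A-A^a|\le2|A-\tilde A(c_a)|$ and the closed cubes have overlap at most $2^{N+1}$, the sum of the numbers
$$
\beta_a=\int_{\overline U_a}|A-A^a|\,d\sigma
$$
can be made arbitrarily small. In case (a), \eqref{e:si} gives $[\Pi_aDb]_{U_a}\le C\beta_a$, and we are done.

In case (b) we get $[\partial_jb_i]_{U_a}\le C\beta_a$ for $j>i$. It remains to bound the partial traces $d_k=\sum_{i\le k}\partial_ib_i$ for $k<N$, since $d_N=\dive b$ is subcritical. For $\Lambda\ge1$ let $q(\xi)=\sum_{i\le k}\xi_i^2+\Lambda^2\sum_{j>k}\xi_j^2$. Let $T^0$ and $T^{ij}$, $i\le k<j$, be the kernels with symbols $\sum_{i\le k}\xi_i^2/q$ and $\Lambda\xi_i\xi_j/q$. The entries of $Db(t)$ have bounded Fourier transforms, and comparing them gives
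\begin{equation}\label{e:trace}
d_k=T^0*\dive b+\sum_{i\le k<j}T^{ij}*\big(\Lambda\,\partial_jb_i-\Lambda^{-1}\partial_ib_j\big).
\end{equation}

The first term is subcritical. Indeed, take a cutoff $\chi$ equal to $1$ on $B_{\lambda+4}$. Lemma~\ref{l:si} applies to $T^0*(\chi\dive b)$. To compute $T^0*((1-\chi)\dive b)$ on $B_{\lambda+2}$ we may smoothly remove the part of $T^0$ near the origin. The remaining kernel has integrable Fourier transform, so this term is in $L^1((0,T);L^\infty(B_{\lambda+2}))$.

Next, $T^{ij}(x)=(\det D)\,T(Dx)$, where $T$ is the kernel of a double Riesz transform and $D$ multiplies the first $k$ coordinates by $\Lambda$. As $|Dx|\ge|x|$, we find $\|T^{ij}\|_{(p)}\le C_p\Lambda^{N(1-1/p)}\le C_p\Lambda^{1/2}$ for $p$ close to $1$. By \eqref{e:trace} and Lemmas~\ref{l:alg} and \ref{l:si},
$$
[d_k]_{U_a}\le C\Lambda^{3/2}\beta_a+C\Lambda^{-1/2}\sigma(\overline U_a).
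$$
Choose first $\Lambda$ and then the covering.
\end{proof}

\subsection{Singular integrals of $BV$ functions}

Let $b_i=\sum_lK_{il}*f_l$ with $f\in L^1((0,T);BV(\RN;\R^m))$. Then \eqref{e:rep} holds with the measures $e_i\otimes Df_l$. As in \cite{Am,Ng} we use Alberti's theorem \cite{Al}: the polar matrix of $D^sf$ has rank one almost everywhere. So at $\sigma$-a.e.\ point the densities are multiples of the matrices $e_i\otimes\nu$, for a single unit vector $\nu$. In a frame with first vector $\nu$ and $h=1$, only their first columns are non-zero. By Proposition~\ref{p:tri}(a), {\bf(R2)} holds whatever the divergence of $b$.

\section{Estimates of anisotropic increments}

Fix $\psi\in C_c^\infty(B_1)$ with integral $1$. For $f\in L^1_\loc(\RN)$ set $f^s=\psi_s*f$. Then
\begin{equation}\label{e:ds}
\partial_sf^s=-\sum_j(y_j\psi)_s*\partial_jf .
\end{equation}

\begin{lemma}
For $\tau\le s\le1/2$ and $0<\beta\le1$,
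\begin{align}
|f^s(x)-f^\tau(x)|&\le Cs\,\IG_\tau Df(x),\label{e:a}\\
|\partial_jf^{\beta s}(w)|&\le C_\beta\,\IG_\tau\partial_jf(x)\qquad\text{if }|w-x|\le s,\label{e:b}\\
\fint_{B_s(x)}|f-f^{\beta s}|&\le C\beta^{1/2}s\,\IG_\tau Df(x).\label{e:c}
\end{align}
\end{lemma}

\begin{proof}
Integrating \eqref{e:ds} gives \eqref{e:a}. For \eqref{e:b}, regard $\psi_{\beta s}(w-\cdot)$ as a test function at scale $2s$ around $x$. For \eqref{e:c}, let $|g|\le1_{B_s(x)}$ and $u\le s$. The convolution of $g$ with the reflection of $(y_j\psi)_u$ is smooth, supported in $B_{2s}(x)$, and has $C^{1/2}$ seminorm at most $Cu^{-1/2}$. By duality,
$$
\fint_{B_s(x)}|\partial_uf^u|\le C(s/u)^{1/2}\,\IG_\tau Df(x).
$$
Integrate over $0<u<\beta s$.
\end{proof}

In the next estimate, the extent of the box in the directions outside $J$ affects only the coefficient of the derivatives in those directions.

\begin{lemma}\label{l:box}
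There is a function $\Gamma$, depending only on $N$, with the following property. Let $J\subset\{1,\dots,N\}$, $1\le R\le R'$ and $\tau\le d\le(2\sqrt NR')^{-1}$. Let $B$ be a box with all sides at least $d$, whose points $w$ satisfy $|w_j-x_j|\le Rd$ for $j\in J$ and $|w_j-x_j|\le R'd$ for $j\notin J$. Then
$$
\fint_B|f-f^\tau(x)|\le d\,\Big(\Gamma(R)\,\IG_\tau Df(x)+\Gamma(R')\sum_{j\notin J}\IG_\tau\partial_jf(x)\Big).
$$
\end{lemma}

\begin{proof}
After subdividing, assume that the sides of $B$ lie in $[d,2d]$. Write $B=B^*+v$, where $v_j=0$ for $j\in J$ and $B^*$ is centred at $x_j$ in each direction $j\notin J$. Then $B^*\subset B_s(x)$ with $s=\sqrt NRd$. Estimates \eqref{e:a}--\eqref{e:c} with $\beta=1$ give
$$
\fint_{B^*}|f-f^\tau(x)|\le CR^{N+1}d\,\IG_\tau Df(x).
$$
Both boxes lie in $B_{s'}(x)$ with $s'=\sqrt NR'd$. Comparing $f$ with $f^{\beta s'}$ and using \eqref{e:c} and \eqref{e:b},
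$$
\fint_{B^*}|f(\cdot+v)-f|\le C(R')^{N+1}\beta^{1/2}d\,\IG_\tau Df(x)+C_\beta R'd\sum_{j\notin J}\IG_\tau\partial_jf(x).
$$
Take $\beta=(R')^{-2N-2}$.
\end{proof}

\section{The fundamental estimate and its optimality: main theorems and corollaries}

\begin{theorem}\label{t:fund}
Let $b$ satisfy {\bf(R2)}. Let $b'$ and $\bar b$ satisfy {\bf(R1)} and have regular Lagrangian flows $X$ and $\bar X$, with compressibility constants $L$ and $\bar L$. For all $\gamma,r,\eta>0$ there are $\lambda,C>0$ such that
$$
\big|\{x\in B_r:\ \sup_t|X(t,x)-\bar X(t,x)|>\gamma\}\big|\le C\int_0^T\!\!\int_{B_\lambda}\big(|b-b'|+|b-\bar b|\big)\,dx\,dt+\eta .
$$
The radius $\lambda$ depends only on $r,\eta,L,\bar L$ and the norms in {\bf(R1)}. The constant $C$ depends in addition on $N,T,\gamma$ and $b$. In the case of a fixed frame, it depends on $b$ only through the bound in \eqref{e:crit} for $Db$ and the rate of convergence in \eqref{e:crit} for $\Pi Db$, on $B_{\lambda+1}$.
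\end{theorem}

For $b'=b$ this is \eqref{e:fund}. By Section~\ref{ss:split} it contains \cite[Theorem 6.1]{BBC}, including the dependence of the constants. For $b$ satisfying {\bf(R1)} and {\bf(R2)}, the usual consequences follow as in \cite[Section 6]{BC}:
\begin{itemize}
\item There is at most one regular Lagrangian flow of $b$.
\item If $b_n\to b$ in $L^1_\loc$, with uniform bounds in {\bf(R1)} and with flows $X_n$ of uniformly bounded compressibility, then $X_n$ converges to a regular Lagrangian flow of $b$, locally in measure and uniformly in time.
\item In particular, by mollification, the flow exists if $[\dive b]^-\in L^1((0,T);L^\infty(\RN))$.
\end{itemize}

The second theorem gives the two obstructions.

\begin{theorem}\label{t:counter}
Let $N\ge2$, $0<\alpha<1$, and let $P$ be one of the sets
$$
\text{\rm(A)}\quad\{(1,2),(2,3),\dots,(k,1)\},\ \ 2\le k\le N,\qquad\qquad\text{\rm(B)}\quad\{(1,1),(2,2)\}.
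$$
There is a compactly supported field $b\in L^\infty((0,1);C^\alpha(\RN))$ with two distinct regular Lagrangian flows, such that
$$
Db(t)=K*\mu_t+g(t).
$$
Here $g\in L^1((0,1)\times\RN)$, the $\mu_t$ are non-negative measures of mass at most $1$, and $K$ is a matrix of odd kernels of fundamental type whose entries outside $P$ vanish. In case {\rm(A)}, $\dive b=0$ and both flows preserve the Lebesgue measure.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:class}]
In both versions, (iii) implies (i) by Proposition~\ref{p:tri} and Theorem~\ref{t:fund}, and (i) implies (ii). Assume (ii), and regard the off-diagonal part of $P$ as a directed graph. By case (A) it has no cycle, so the coordinates can be ordered in such a way that $P\subset\{j\le i\}$. When the divergence is not restricted, case (B) also excludes two diagonal entries.
\end{proof}

\section{Proof of the fundamental estimate (Theorem~\ref{t:fund})}

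By \eqref{e:super}, choose $\lambda$ so that the set $\Omega$ of points of $B_r$ whose two trajectories stay in $B_\lambda$ satisfies $|B_r\setminus\Omega|\le\eta/2$. Let $\mathcal E$ be the integral in the statement, and let $m$ bound \eqref{e:crit} for $Db$ on $B_{\lambda+1}$. Define
$$
\rho_t\La^N=L^{-1}X(t,\cdot)_\#(1_\Omega\La^N).
$$
Then $0\le\rho\le1_{B_\lambda}$ and $\partial_t\rho+\dive(\rho b')=0$. In this section $C$ depends only on $N$.

\subsubsection*{Step 1. The parameters}

Let $\var,\theta\in(0,1)$. In Step 5, $\theta$ will be fixed in terms of $\var$. Set $R_0=1$ and choose successively $R_j\ge2R_{j-1}$ with
\begin{equation}\label{e:R}
\Gamma(4R_{j-1})\le\var\theta^2R_j,\qquad j=1,\dots,N.
\end{equation}
We write $C_*$ for constants depending only on $N,\var,\theta$.

Given $\omega>0$, take the sets $U_a$ and the frames of {\bf(R2)}. Take smooth $\zeta_a\ge0$, compactly supported in $U_a$, with sum $1$ on $[0,T]\times\overline B_\lambda$. Fix $d_0$ so that $10\sqrt NR_Nd_0$ is less than $1$ and less than each distance between $\spt\zeta_a$ and the complement of $U_a$. Finally, let $0<\delta<\min\{\var,d_0\}$ and set
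$$
\tau=\delta^2,\qquad\mathcal D=\{2^{-k}:k\in\mathbb N\}\cap[\delta,d_0],\qquad\sg=\IG_\tau Db,\qquad\su_a=\IG_\tau(\Pi_aDb).
$$

\subsubsection*{Step 2. The functional}

Fix an initial point in $\Omega$. Denote its two trajectories by $x(t)$ and $y(t)$, and put $z=y-x$. Until the end of Step 5 we work in the frame of one set $U_a$.

For $d\in\mathcal D$ let $r_j=R_jd$. Let $\ell_j=r_j$ for $j\ne h$, and $\ell_h=r_{h-1}$. Fix $\varphi_0\in C_c^\infty((-3,3)^N)$ with $1_{[-2,2]^N}\le\varphi_0\le1$, and set
$$
\varphi(w)=\frac{\varphi_0(w_1/\ell_1,\dots,w_N/\ell_N)}{6^N\ell_1\cdots\ell_N}.
$$
Let $x^\xi$ be the point $x$ with its $h$-th coordinate replaced by $\xi$. The mass between the particles and their distance at scale $d$ are
$$
H_d=\int_{x_h}^{y_h}(\varphi*\rho_t)(x^\xi)\,d\xi,\qquad
\IN_d=\max\Big\{\frac{|z_1|}{r_1},\dots,\frac{|z_N|}{r_N},\frac{|H_d|}{\theta r_h}\Big\}.
$$
Both are absolutely continuous in time. With $F(s)=\min\{1,(2s-1)^+\}$, define
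$$
\Phi_a=\sum_{d\in\mathcal D}F(\IN_d).
$$
Put $\|z\|=\max_j|z_j|/R_j$. Since $|H_d|\le|z_h|$, we have $\|z\|/d\le\IN_d\le\|z\|/(\theta d)$. Consequently
\begin{equation}\label{e:comp}
|\Phi_a-\Phi_*|\le C_*,\qquad\text{where }\Phi_*=\#\{d\in\mathcal D:d\le|z|\}.
\end{equation}
Call $d$ \emph{active} if $1/2\le\IN_d\le1$. At any time, at most $2+\log_2(1/\theta)\le2/\theta$ scales are active. For a.e.\ $t$ only these contribute to $\dot\Phi_a$, and $\dot\IN_d$ is the derivative of any term attaining the maximum.

In Steps 3--5 we assume that $(t,x)\in\spt\zeta_a$ and that $d$ is active. Then $|z_j|\le r_j$ for all $j$, and $(t,y)\in U_a$.

\subsubsection*{Step 3. The coordinates $j\ne h$}

Set
\begin{align*}
e&=|\dot x-b^\tau(x)|+|\dot y-b^\tau(y)|+\delta^{-N}\|b(t)-b'(t)\|_{L^1(B_\lambda)},\\
E&=\var\theta^2\big(\sg(x)+\sg(y)\big)+C_*\big(\su_a(x)+\su_a(y)+e/\delta\big).
\end{align*}
Let $B$ be a box with sides at least $d$ on which $|w_k-x_k|\le4r_k$ for all $k$. For $j\ne h$, apply Lemma~\ref{l:box} with $J=\{1,\dots,j-1\}$, $R=4R_{j-1}$ and $R'=4R_N$. The derivatives of $b_j$ outside $J$ are constrained entries, so \eqref{e:R} gives
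\begin{equation}\label{e:key}
\fint_B|b_j-b_j^\tau(x)|\le r_jE .
\end{equation}
The same holds for $j=h$ provided $|w_h-x_h|\le4r_{h-1}$ on $B$: take $J=\{1,\dots,h\}$ and $R=4R_{h-1}$. Both statements remain true with $y$ in place of $x$.

Using \eqref{e:key} at $x$ and at $y$, for the cube of side $d$ centred at $y$, we get
\begin{equation}\label{e:zj}
|\dot z_j|\le Cr_jE,\qquad j\ne h.
\end{equation}

\subsubsection*{Step 4. The mass between the particles}

Differentiate $H_d$ with the continuity equation, and integrate in $\xi$ the term containing $\partial_h$. This gives
\begin{align*}
\dot H_d={}&\varphi*\big(\rho\,(\dot y_h-b'_h)\big)(x^{y_h})-\varphi*\big(\rho\,(\dot x_h-b'_h)\big)(x)\\
&+\sum_{j\ne h}\int_{x_h}^{y_h}\partial_j\varphi*\big(\rho\,(\dot x_j-b'_j)\big)(x^\xi)\,d\xi .
\end{align*}
Let $B^\xi$ be the box with centre $x^\xi$ and half-sides $3\ell_k$. The convolutions are bounded by averages over $B^\xi$, with a factor $C/r_j$ in the case of $\partial_j\varphi$. Replacing $\dot x,\dot y,b'$ by $b^\tau(x),b^\tau(y),b$ changes each average by at most $e$.

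On $B^{x_h}$ we have $|w_h-x_h|\le3r_{h-1}$, and on $B^{y_h}$ we have $|w_h-y_h|\le3r_{h-1}$. So \eqref{e:key} with $j=h$ bounds the first two terms by $Cr_hE$. By \eqref{e:key} with $j\ne h$, each remaining term is at most $C|z_h|E$. Hence
\begin{equation}\label{e:H}
|\dot H_d|\le Cr_hE .
\end{equation}

\subsubsection*{Step 5. Nearly empty boxes}

There remains the case $\IN_d=|z_h|/r_h$. Then $r_h/2\le|z_h|\le r_h$, which happens for at most two scales, and $|H_d|\le\theta r_h$. Consider the box
$$
B=\big\{w:\ |w_j-x_j|<2r_j\text{ for }j\ne h,\ \ \dist(w_h,[x_h,y_h])<r_{h-1}\big\}.
$$
It contains $x$ and lies in the slice $U_a(t)$. For $w\in B$, the points $\xi$ between $x_h$ and $y_h$ with $|\xi-w_h|\le2r_{h-1}$ fill a length at least $r_{h-1}$. Thus $\int_B\rho\le C|H_d|\prod_{j\ne h}r_j$, and so $\fint_B\rho\le C_0\theta$ with $C_0=C_0(N)$.

Let $s=\var r_h\ge\tau$. For any $w\in B$ put $x^*=(x_1,\dots,x_h,w_{h+1},\dots,w_N)$, and define $y^*$ likewise. Then $x^*$ and $y^*$ are within $3\sqrt Nr_h$ of $w$. They are obtained from $x$ and $y$ by moving at most $3\sqrt Nr_N$ in the directions $j>h$. Estimates \eqref{e:a} and \eqref{e:b} give
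\begin{gather*}
|b_h^\tau(x)-b_h^s(x)|\le C\var r_h\,\sg(x),\qquad|b_h^s(x)-b_h^s(x^*)|\le C_*r_h\,\su_a(x),\\
|b_h^s(x^*)-b_h^s(y^*)|\le C_\var r_h\,\sg(w),
\end{gather*}
and the first two also hold for $y$. The constant $C_\var$ depends on $N$ and $\var$ but \emph{not on $\theta$}.

Let $\sv_a(t,x)$ be the supremum of $\operatorname*{ess\,inf}_{B'}\sg(t,\cdot)$ over all boxes $B'$ with rational vertices such that $x\in B'\subset U_a(t)$ and $\fint_{B'}\rho_t\le2C_0\theta$. It is $0$ if there is no such box. Since $B$ contains such a box, we have shown that
\begin{equation}\label{e:zh}
|\dot z_h|/r_h\le C\theta^{-2}E+C_\var\sv_a(t,x).
\end{equation}
For $c>0$, the set $\{\sv_a(t,\cdot)>c\}$ is a union of boxes on which $\rho_t$ has mean at most $2C_0\theta$. Up to a null set, it is contained in $U_a(t)\cap\{\sg>c\}$. Applying Lemma~\ref{l:sol} and integrating in $c$,
\begin{equation}\label{e:vac}
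C_\var\int\rho_t\,\sv_a\,dx\le CC_\var\theta^{1/N}\int_{U_a(t)}\sg\,dx\le\var\int_{U_a(t)}\sg\,dx,
\end{equation}
where the last inequality is our choice of $\theta$.

Summing \eqref{e:zj}, \eqref{e:H} and \eqref{e:zh} over the active scales, we obtain for $(t,x)\in\spt\zeta_a$
\begin{equation}\label{e:dphi}
|\dot\Phi_a|\le\sum_{w=x,y}1_{U_a}(t,w)\big(C\var\,\sg+C_*\su_a\big)(t,w)+CC_\var\sv_a(t,x)+C_*\frac e\delta .
\end{equation}

\subsubsection*{Step 6. Gluing the frames and conclusion}

Let $\Phi=\sum_a\zeta_a(t,x(t))\Phi_a$, so that $\Phi(0)=0$. Since $\sum_a\zeta_a=1$ along the trajectory,
$$
\dot\Phi=\sum_a\zeta_a\dot\Phi_a+\sum_a(\Phi_a-\Phi_*)\frac d{dt}\zeta_a(t,x(t)).
$$
By \eqref{e:comp}, the second sum is at most $1+|b'(t,x)|$ times a constant independent of $\delta$. Integrate over $(0,T)\times\Omega$, using \eqref{e:dphi}, \eqref{e:vac}, the compressibility bounds and the bounded overlap:
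$$
\int_\Omega\sup_t\Phi\le(L+\bar L)\Big[C\var\int_0^T\!\!\int_{B_{\lambda+1}}\sg+C_*\sum_a\int_{U_a}\su_a+\frac{C_*}\delta\|b-b^\tau\|_{L^1((0,T)\times B_\lambda)}\Big]+C'+C''\mathcal E .
$$
Here $C'$ is independent of $\delta$, and $C',C''$ depend on the two flows only through $\lambda,L,\bar L$.

By \eqref{e:ds} and criticality, the norm of $b-b^\tau$ is at most $Cm\tau|\log\tau|$. For small $\delta$, \eqref{e:comp} shows that $|z|>\gamma$ implies
$$
\Phi\ge\log_2(\min\{\gamma,d_0\}/\delta)-1-C_*\ge|\log\delta|.
$$
Recalling that $\tau=\delta^2$, we conclude that
$$
\big|\Omega\cap\{\sup_t|X-\bar X|>\gamma\}\big|\le C(L+\bar L)(\var m+C_*\omega)+o(1)+C''\mathcal E ,
$$
where $o(1)$ tends to $0$ with $\delta$. Choose $\var$, then $\omega$, then $\delta$, so that the terms other than $C''\mathcal E$ add up to at most $\eta/2$. For a fixed frame we use the single set $\R\times B_{\lambda+1}$. Then $C'=0$, and the dependence of the constants is as stated. \qed

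\section{Proof of non-uniqueness (Theorem~\ref{t:counter})}

Let $Q=(0,1)^N$, let $E_{ij}=e_i\otimes e_j$, and let $V$ be the span of the $E_{ij}$ with $(i,j)\in P$. Put $G=\mathrm{Diag}(2,\frac12,1,\dots,1)$. We fix factorizations of $G$ and $G^{-1}$ into \emph{letters} $I+sE_{ij}$, $(i,j)\in P$. In case (A) they exist, because commutators of such matrices give all the elementary matrices of $SL_k(\R)$. In case (B) we take
$$
G=(I-\tfrac12E_{22})(I+E_{11}),\qquad G^{-1}=(I-\tfrac12E_{11})(I+E_{22}).
$$
In both cases the partial products, read from the right, have determinant $1$ or $2$. Constants $C$ may now depend on these letters.

\subsubsection*{Step 1. Schemes and their nesting}

A \emph{scheme} with parameters $(\ell,\vartheta,m)$ consists of the following objects.
\begin{itemize}
\item A Borel field $w$ on $[0,1]\times\RN$, vanishing outside $Q$ and uniformly Lipschitz in $x$, whose flow $W_t$ satisfies $W_1=\mathrm{id}$.
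\item Finitely many disjoint intervals $[t_0,t_0+\vartheta)\subset[0,1)$, called \emph{slots}.
\item For each slot, $m$ open subsets of $Q$, called \emph{sources}. For $t$ in the slot, $W_t$ maps each of them onto a cube $c(t)+\ell Q$, called a \emph{cell}, on which $w_t$ is constant. The Jacobian of these maps is one and the same constant. The sources of all the slots are pairwise disjoint.
\item A smooth odd kernel $K:\RN\to V$ supported in $\{\ell<|x|<1\}$.
\end{itemize}
We set $\kappa=m\ell^N/\vartheta$. The \emph{size} of $K$ is $\sup(|x|^N|K|+|x|^{N+1}|\nabla K|)$.

If $t$ lies in a slot, a measure is \emph{adapted} at time $t$ if it is the average of $m$ probability measures, one on each closed cell. At the other times only the zero measure is adapted. The scheme has \emph{defect} at most $\epsilon$ if the slots and the sources each have total measure at least $1-\epsilon$, and there is a function $e$ with $\int_0^1e\le\epsilon$ such that
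\begin{equation}\label{e:defect}
\|Dw_t-K*\nu\|_{L^1}\le e(t)\qquad\text{for every $\nu$ adapted at time $t$.}
\end{equation}

To \emph{nest} $\IS'$ in $\IS$, add to $w$, in every cell and during its slot, the field
$$
\frac\ell\vartheta\,w'\Big(\frac{t-t_0}\vartheta,\frac{x-c(t)}\ell\Big).
$$
The particles of the cell perform the rescaled flow $W'$. Since $W_1'=\mathrm{id}$, they then resume their old trajectories. The rescaled slots and cells of $\IS'$ define a scheme $\IS\nest\IS'$, to which we give the kernel $K+\kappa K'_\ell$. The parameters, the numbers $\kappa$, and the total measures of slots and sources are multiplicative.

Consider a finite or infinite nesting $\IS_1\nest\IS_2\nest\cdots$, with kernels $K^k$ and defects at most $\epsilon_k$. Let $u^k$ be the field added at level $k$. The subscript $<k$ denotes products over the preceding levels, and $\tilde K^k=\kappa_{<k}(K^k)_{\ell_{<k}}$. Let $\mu_t$ be adapted at every level if $t$ lies in a slot at every level, and let $\mu_t=0$ otherwise. Then
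\begin{equation}\label{e:nest}
\|Du^k_t-\tilde K^k*\mu_t\|_{L^1}\le\tilde e_k(t),\qquad
\int_0^1\tilde e_k\le\kappa_{<k}\Big(\epsilon_k+\|K^k\|_{L^1}\sum_{l>k}\epsilon_l\Big),
\end{equation}
with $\tilde e_k$ independent of the choice of $\mu$. Indeed, outside the slots of level $k-1$ the norm is zero. Inside them, rescaling \eqref{e:defect} in each cell and summing gives the bound $\kappa_{<k}e_k$, evaluated at the rescaled time. The exception is when $t$ lies in a slot of level $k$ but $\mu_t=0$. In that case we add $\kappa_{<k}\|K^k\|_{L^1}$, and these times have measure at most $\sum_{l>k}\epsilon_l$.

\subsubsection*{Step 2. A travelling wave}

From now on $n$ is large and $\epsilon=2^{-n}$.

\begin{lemma}\label{l:wave}
For each letter $F=I+sE_{ij}$ there is a scheme with $\ell=\epsilon^4/2$, $\vartheta=\epsilon^4$, $\kappa\le\det F$ and defect at most $C\epsilon$, in which sources are mapped to cells by affine maps with linear part $F$. Its kernel has size at most $C/n$ and $\|K\|_{L^1}\le C$. Moreover $|Dw|\le C\epsilon^{-3}$, $\frac12\le\det DW_t\le2$, and $\dive w=0$ if $i\ne j$.
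\end{lemma}

\begin{proof}
Let $\phi\in C_c^\infty(-1,1)$ be even, equal to $1$ on $[-\frac12,\frac12]$ and non-increasing on $[0,1]$. Set
$$
f(y)=\frac yn\sum_{l=2n+1}^{3n}\phi(2^ly).
$$
Then $f$ is odd, vanishes for $|y|\ge\epsilon^2/2$, and equals $y$ for $|y|\le\epsilon^3/2$. For each $y$, at most one of the $\phi(2^ly)$ is in its transition region. Hence
\begin{equation}\label{e:f}
-\frac Cn\le f'\le1,\qquad|y||f''|+|y|^2|f'''|\le\frac Cn .
\end{equation}
Let $x'$ denote the variables other than $x_j$, and let $Q'=(0,1)^{N-1}$. Take $\chi\in C_c^\infty(Q')$ with $0\le\chi\le1$, equal to $1$ at distance at least $\epsilon^2$ from $\partial Q'$, and with $|D^k\chi|\le C\epsilon^{-2k}$ for $k\le3$.

For $0\le a\le1$ define a diffeomorphism $\Theta_a$ as follows. If $i=j$, let $\Theta_a(x)=x+as\chi(x')f(x_j)e_j$. If $i\ne j$, let $\Theta_a$ be the flow of the divergence free field
$$
s\chi(x')f(x_j)e_i-s\,\partial_i\chi(x')\Big(\int_{-\infty}^{x_j}f\Big)e_j .
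$$
In both cases $\Theta_a$ is the identity outside $\{x'\in Q',\ |x_j|\le\epsilon^2\}$, and its Jacobian lies in $[\frac12,2]$. We have $|D\Theta_a^{\pm1}|\le C$ and $|D^2\Theta_a|\le C\epsilon^{-3}$, and the velocity field of $a\mapsto\Theta_a$ has gradient bounded by $C$. If $x'\in Q'$ is at distance at least $C\epsilon^2$ from $\partial Q'$, then $\Theta_1(x)=x+sf(x_j)e_i$. Define
$$
W_t(x)=\Theta_1(x-te_j)+te_j,\qquad\epsilon\le t\le1-\epsilon .
$$
On $[0,\epsilon]$ and $[1-\epsilon,1]$, join this path to the identity by the translated isotopy $\Theta_a$, run at constant speed. At those times $\|Dw_t\|_{L^1}\le C\epsilon$.

For $\epsilon\le t\le1-\epsilon$ we have $w_t\circ W_t=e_j-\partial_j\Theta_1(\cdot-te_j)$, so $|Dw|\le C\epsilon^{-3}$. For $x'\in Q'$ at distance at least $C\epsilon^2$ from $\partial Q'$,
$$
w_t(x)=v(x_j-t)e_i,\qquad
v=\begin{cases}-sf'&i\ne j,\\-sf'\circ(\mathrm{id}+sf)^{-1}&i=j.\end{cases}
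$$
The function $v'$ is odd and supported in $\{\epsilon^3/4\le|y|\le\epsilon^2/2\}$. By \eqref{e:f}, $|y||v'|+|y|^2|v''|\le C/n$. With an even $\beta\in C_c^\infty(B_1^{N-1})$ of integral $1$, set
$$
K(x)=v'(x_j)\,|x_j|^{1-N}\beta(x'/|x_j|)\,E_{ij}.
$$
This kernel is odd and has size at most $C/n$. Also $\|K\|_{L^1}\le C$ and $\|\nabla K\|_{L^1}\le C\epsilon^{-3}$.

Divide $[\epsilon,1-\epsilon)$ into slots of length $\epsilon^4$. At the initial time $t_0$ of a slot, the cells are the cubes of side $\epsilon^4/2$ tiling
$$
\{x'\in(\epsilon,1-\epsilon)^{N-1},\ 0<x_j-t_0<\epsilon^4\det F\}.
$$
Their sources lie in $\{0<x_j-t_0<\epsilon^4\}$, and on them $W_t(x)=Fx-ste_i$ throughout the slot. So the sources are disjoint, their total measure is $(1-2\epsilon)^N$, and $\kappa=(1-2\epsilon)^{N-1}\det F$.

It remains to prove \eqref{e:defect} in the slots. Let $\nu_0$ be the surface measure on $\{x'\in Q',\ x_j=t\}$. Since $\int K\,dx'=v'(x_j)E_{ij}$, the functions $Dw_t$ and $K*\nu_0$ agree outside the set where $|x_j-t|\le\epsilon^2$ and $\dist(x',\partial Q')\le C\epsilon^2$. This set has measure at most $C\epsilon^4$, and both functions are bounded by $C\epsilon^{-3}$. An adapted $\nu$ can be moved, by displacements of at most $C\epsilon^4$, to the normalized restriction of $\nu_0$ to $\{x'\in(\epsilon,1-\epsilon)^{N-1}\}$. That measure is within $C\epsilon$ of $\nu_0$ in total variation. Therefore
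$$
\|Dw_t-K*\nu\|_{L^1}\le C\epsilon+C\epsilon^4\|\nabla K\|_{L^1}+C\epsilon\|K\|_{L^1}\le C\epsilon .\qedhere
$$
\end{proof}

\subsubsection*{Step 3. A contraction made of three shears}

Let $\{i,j\}=\{1,2\}$ and $|a|\le\epsilon^3$. Cut off the stream function $ax_j^2/2$ within distance $\epsilon$ of $\partial Q$. This gives a divergence free field in $C_c^\infty(Q)$ with gradient at most $C\epsilon$. Its time-one map $S_{ij}^a$ equals $I+aE_{ij}$ on $[2\epsilon,1-2\epsilon]^N$.

Tile the box $G^{5n}Q$, whose sides are $\epsilon^{-5},\epsilon^5,1,\dots,1$, by cubes of side $\epsilon^5$. Let $S$ act in each of them as a rescaled copy of $S_{21}^a$, with $a=-(1-\epsilon^3)\epsilon^4$. Define measure preserving diffeomorphisms of $Q$ by
$$
T_1=S_{12}^{\epsilon^6},\qquad T_2=G^{-5n}\circ S\circ G^{5n},\qquad T_3=S_{12}^{-\epsilon^3},\qquad\Psi=T_3\circ T_2\circ T_1 .
$$
Away from the cutoffs, the linear part of $T_2$ is $I-(1-\epsilon^3)\epsilon^{-6}E_{21}$. So the three linear parts act successively by
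$$
e_2\ \mapsto\ \epsilon^6e_1+e_2\ \mapsto\ \epsilon^6e_1+\epsilon^3e_2\ \mapsto\ \epsilon^3e_2 .
$$
Start with two points $x$ and $x+\zeta e_2$, where $0<\zeta\le\epsilon^6$. In each of the three shears, their distance is at most $\epsilon$ times the side of the cube in which the shear acts. Thus both points stay in the same affine pieces, except for $x$ in a set of measure $C\epsilon$. Since $\Psi$ preserves measure, we may iterate. Outside a set of measure $C(k+1)\epsilon$ we have $x+\zeta e_2\in Q$ and
\begin{equation}\label{e:contr}
\Psi^k(x+\zeta e_2)-\Psi^k(x)=\epsilon^{3k}\zeta e_2 .
\end{equation}

\subsubsection*{Step 4. The building block}

The map $T_2$ is cheap in $W^{1,1}$ if it is performed while the particles are deformed by $G^{5n}$. The factor $1/n$ in Lemma~\ref{l:wave} lets us repeat this of the order of $n$ times with a kernel of bounded size.

\begin{propos}\label{p:block}
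There is an integer $A$ such that for all large $n$ there is a scheme $\IS_n$ with the following properties.
\begin{itemize}
\item[(i)] The defect is at most $2^{-n/2}$ and $\kappa\le1+2^{-n/2}$. The kernel has size at most $CA$, and $\|K\|_{L^1}\le CAn^2$.
\item[(ii)] $2^{-An^2}\le\ell\le\frac12$, $\ \ell^{1-\alpha}\le\vartheta$, and $\|w_t\|_{C^\alpha}\le2^{-n}$.
\item[(iii)] $\frac12\le\det DW_t\le4$, and the maps from sources to cells have Jacobian $1$. In case {\rm(A)}, $\dive w=0$.
\item[(iv)] Each source $O$ carries an integer $k(O)\in[0,An]$, and the mean of these integers is $An/2$. If $0<\zeta\le2^{-6n}\ell$, then for all $x\in O$ outside a set of measure $2^{-n/2}|O|$ we have $x+\zeta e_2\in O$ and, during the slot of $O$,
$$
W_t(x+\zeta e_2)-W_t(x)=2^{-3nk(O)}\zeta e_2 .
$$
\end{itemize}
\end{propos}

\begin{proof}
Let $M$ and $A$ be integers to be fixed, and let $q=An$. Nest the schemes of Lemma~\ref{l:wave} along the factorization of $G$, repeated $5n$ times, and call the result $\IZ_+$. Do the same with $G^{-1}$ to get $\IZ_-$. For $1/\sigma\in\mathbb N$, let $\IP_\sigma$ be the scheme with $w=0$, $K=0$, the single slot $[\epsilon,1)$, and the cubes of side $\sigma$ tiling $Q$ as cells. We call $[0,\epsilon)$ its \emph{pause}. Set
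$$
\IZ'=\IP_{2^{-Mn^2}}\nest\IZ_+\nest\IP_1\nest\IZ_-,\qquad\IZ=\IZ'\nest\IP_{1/(2q)} .
$$
These two schemes have the same field and kernel. They have at most $Cn$ levels. All the products $\kappa_{<k}$ are at most $3$, and the full product is at most $(1-\epsilon)^{-3}$. By \eqref{e:nest}, their defects are at most $Cn^2\epsilon$. The kernels of different levels have disjoint supports, so the total kernel has size at most $C/n$ and $L^1$ norm at most $Cn$. The Jacobian of the flow is the determinant of a partial product of letters times the Jacobian of at most one further wave. Hence it lies in $[\frac12,4]$.

Each source $O$ of $\IZ$ is a cube of side $\ell$, which we identify with $Q$ by a homothety. Before its slot it goes through three pauses. During these, the flow $Z_t$ of $\IZ$ is affine on $O$, with linear parts $I$, $G^{5n}$ and $I$. Replace $Z_t$ by $Z_t\circ Y_t$, where $Y_t$ is the identity outside the sources. In each source, $Y_t$ performs the isotopies leading to $T_1,T_2,T_3$ during the three pauses, and is otherwise constant in time.

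The added velocity field is divergence free and vanishes during the slots. In the second pause it is a rescaled copy of the field generating $S$. Its gradient therefore has norm at most $C\epsilon$ in $L^1((0,1)\times\RN)$. In the slot of $O$ and at time $1$, we have $Y_t=\Psi$ on $O$. Using $T_3^{-1},T_2^{-1},T_1^{-1}$ instead, we obtain $\Psi^{-1}$ in the same way.

Now divide $[0,1]$ into $2q$ equal \emph{rounds}, and run the modified flow in each of them, accelerated by $2q$. Use $\Psi$ in the first $q$ rounds and $\Psi^{-1}$ in the others. The resulting flow $W_t$ has $W_1=\mathrm{id}$.

Label each source by the position $r\in\{1,\dots,2q\}$, in the direction $e_1$, of its cube in the last subdivision $\IP_{1/(2q)}$. The slots of $\IS_n$ are the copies of the slots of $\IZ$ in all rounds, but in round $r$ we retain only the sources with label $r$. Thus every source of $\IZ$ is used exactly once. Both $m$ and $\vartheta$ are divided by $2q$, so $\kappa$ is unchanged. The kernel of $\IS_n$ is $2q$ times that of $\IZ$.

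During a slot, every cell of $\IZ'$ contains the same number of retained cells. So a measure adapted to $\IS_n$ is then adapted to $\IZ'$. We use \eqref{e:defect} for $\IZ'$ in the slots and for $\IZ$ outside them, and find that the defect is at most $Cqn^2\epsilon$. This proves (i) and (iii). A source with label $r$ has undergone $\Psi^k$ when its slot begins, where $k=\min\{r,2q-r\}$. The mean of $k$ is $q/2$, and (iv) follows from \eqref{e:contr}.

Finally, there is an integer $C_1$, independent of $M$ and $A$, such that for $n$ large in terms of $A$
$$
\vartheta\ge2^{-C_1n^2},\qquad|Dw|\le2^{C_1n^2},\qquad2^{-(M+C_1)n^2}\le\ell\le2^{-Mn^2}.
$$
The field $w$ vanishes on the faces of the grid of side $2^{-Mn^2}$. Hence $\|w_t\|_{C^\alpha}\le C2^{(C_1-(1-\alpha)M)n^2}$. Choosing $M\ge(C_1+1)/(1-\alpha)$ and $A=M+C_1$ gives (ii).
\end{proof}

\subsubsection*{Step 5. The vector field}

Take $n_0$ large and consider the infinite nesting $\IS_{n_0}\nest\IS_{n_0+1}\nest\cdots$. Let $b=\sum_nu^n$, and let $X^n$ be the flow of the nesting up to level $n$. By (ii),
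$$
\|u^n_t\|_{C^\alpha}\le C\ell_{<n}^{1-\alpha}\vartheta_{<n}^{-1}2^{-n}\le C2^{-n},
$$
so $b\in L^\infty((0,1);C^\alpha)$. Moreover $|X^n-X^{n-1}|\le\sqrt N\ell_{<n}$, so $X^n$ converges uniformly to a map $X$. Its trajectories are integral curves of $b$, and $X(1,x)=x$. By (iii) every $X^n(t,\cdot)$ has Jacobian at least $\frac12$. Hence $X$ is a regular Lagrangian flow. In case (A), $\dive b=0$ and $X$ preserves measure.

If $t$ lies in a slot at every level, the normalized Lebesgue measures on the cells of level $n$ converge weakly as $n\to\infty$. Their limit $\mu_t$ is adapted at every level. For the other times set $\mu_t=0$. By (i) the products $\kappa_{<n}$ are bounded. So the odd kernels $\tilde K^n$ have bounded size, and their supports lie in disjoint annuli. Their sum $K$, taken as a principal value, is of fundamental type and has values in $V$. By \eqref{e:nest},
$$
\sum_n\int_0^1\|Du_t^n-\tilde K^n*\mu_t\|_{L^1}\,dt\le CA\sum_nn^22^{-n/2}<\infty .
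$$
Therefore $g=Db-K*\mu$ is an integrable function.

\subsubsection*{Step 6. Collisions}

For $x\in Q$ set $x_{n_0}=x$. If $x_n$ lies in a source $O_n$ of $\IS_n$, let $x_{n+1}\in Q$ be its position in the corresponding cell, rescaled to $Q$. The map $x_n\mapsto x_{n+1}$ sends the normalized Lebesgue measure of $O_n$ to that of $Q$. So the procedure never stops on a set of measure at least $\prod_{n\ge n_0}(1-2^{-n/2})>\frac34$. Conditionally on this set, the $O_n$ are independent and uniformly distributed among the sources.

Given $\zeta>0$, define
$$
\zeta_{n_0}=\zeta,\qquad\zeta_{n+1}=2^{-3nk(O_n)}\zeta_n/\ell_n .
$$
Then $\log_2(\zeta_{n+1}/\zeta_n)\le An^2-3nk(O_n)$. The right-hand sides are independent, bounded by $2An^2$ in modulus, and have mean $-An^2/2$. Since $\sum n^4/n^6<\infty$, Kolmogorov's strong law gives
$$
\limsup_nn^{-3}\log_2(\zeta_n/\zeta)\le-A/6\qquad\text{almost surely.}
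$$
As $\ell_n\ge2^{-An^2}$, we can fix $\zeta$ so small that, on a set of measure at least $\frac12$, we have $\zeta_n\le2^{-6n}\ell_n$ for every $n$.

Given $O_{n_0},\dots,O_n$, the number $\zeta_n$ is determined and $x_n$ is uniformly distributed in $O_n$. So the exceptional sets in (iv) remove a total measure of at most $\sum_{n\ge n_0}2^{-n/2}<\frac14$. We are left with a set $E$ of positive measure such that, by induction, $x$ and $x+\zeta e_2$ lie in the same source at every level whenever $x\in E$.

The closures of the corresponding slots shrink to a time $t(x)$, which is a measurable function of $x$. At that time the two trajectories of $X^n$ lie in the same closed cell of level $n$. Letting $n\to\infty$,
$$
X(t(x),x)=X(t(x),x+\zeta e_2),\qquad x\in E .
$$

Replace $E$ by a subset of positive measure and diameter less than $\zeta$, so that it is disjoint from $E+\zeta e_2$. Define $\tilde X$ by exchanging the trajectories of $x$ and $x+\zeta e_2$ after time $t(x)$, for every $x\in E$. The new trajectories are integral curves of $b$. For each $t$, the map $\tilde X(t,\cdot)$ is the composition of $X(t,\cdot)$ with a measure preserving involution. Thus $\tilde X$ is a regular Lagrangian flow with the same image measures as $X$. Since $\tilde X(1,x)=x+\zeta e_2\ne X(1,x)$ on $E$, the two flows are distinct. \qed

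\end{document}
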